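\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb R}\def\CC{\mathbb C}\def\pa{\partial}\def\na{\nabla}
\def\cL{\mathcal L}\def\cK{\mathcal K}\def\cT{\mathcal T}\def\cN{\mathcal N}
\def\cZ{\mathcal Z}\def\cP{\mathcal P}\def\one{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}
\title[Linear stability of circular modons]{On the linear stability of circular modons for the SQG equation and related models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The circular modon of Muraki and Snyder is the basic traveling dipole of the surface quasi-geostrophic (SQG) equation. Its stability has been known only for perturbations that are odd and keep one sign in each half-plane. We settle its linear stability with neither restriction. The spectrum is purely imaginary, the linearized group grows exactly like $t^2$, and every bounded, compactly supported perturbation stays bounded in $L^2$ modulo translations and rotation. The proof uses no formula for the profile. It covers a class of equations that includes generalized SQG with $1/2\le s\le1$ and quasi-geostrophic shallow water, and it also yields spectrally stable modons that move along circles. We then determine the unstable spectrum of the columnar Lamb--Chaplygin dipole in three-dimensional quasi-geostrophic flow. There is exactly one growing mode at each positive vertical wavenumber below an explicit cutoff, and none from the cutoff on.
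\end{abstract}
\maketitle

\section{Introduction}

\subsection{SQG equation and circular modons}
Our subject is the active scalar equation
\begin{equation}\label{eq}
\pa_t\theta+\na^\perp G\theta\cdot\na\theta=0\quad\text{on }\RR^2,\qquad \na^\perp=(\pa_2,-\pa_1).
\end{equation}
The main case is the SQG equation, $G=(-\Delta)^{-1/2}$. We allow any Fourier multiplier $G$ whose symbol has the form
\begin{equation}\label{G}
\widehat G(\xi)=\int_{(0,\infty)}e^{-t|\xi|^2}\,d\mu(t),\qquad \mu((0,t])\le C(\sqrt t+t),
\end{equation}
with $\mu$ a nonzero positive measure. This class contains the following models.

\smallskip
\noindent$\bullet$ $G=(\gamma^2-\Delta)^{-s}$ with $\gamma\ge0$ and $\frac12\le s\le1$, for which $d\mu=\Gamma(s)^{-1}t^{s-1}e^{-\gamma^2t}dt$. When $\gamma=0$ these are the SQG, generalized SQG and Euler equations. When $s=1$ and $\gamma>0$ it is the quasi-geostrophic shallow water (QGSW) equation.

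\noindent$\bullet$ SQG in a fluid of finite depth $H$, for which
\[
\widehat G(\xi)=\frac{\coth(H|\xi|)}{|\xi|}=\frac1H\sum_{n\in\mathbb Z}\frac1{|\xi|^2+\pi^2n^2/H^2}.
\]

Let $B$ be the unit disk. For each such $G$, Proposition \ref{prop:profile} constructs a number $k>0$ and a radially decreasing function $\Phi\in C^{1,1}(\RR^2)$, with support $\overline B$, such that
\begin{equation}\label{Phi}
\Phi-kG\Phi=\tfrac k2|x|^2+\text{const}\quad\text{in }B.
\end{equation}
Given $W>0$ and $\Omega\in\RR$, we define the \emph{circular modon} and its stream function in the moving frame by
\begin{equation}\label{modon}
\theta_*=\Omega\Phi-W\pa_2\Phi,\qquad \Psi=G\theta_*-Wx_2+\tfrac\Omega2|x|^2 .
\end{equation}
By \eqref{Phi},
\begin{equation}\label{relation}
\theta_*=k\Psi+\text{const}\ \text{ in }B,\qquad\theta_*=0\ \text{ outside }B.
\end{equation}
Hence $\na^\perp\Psi\cdot\na\theta_*=0$. In other words, $\theta_*$ gives a Lipschitz solution of \eqref{eq} that is carried by the rigid velocity field $We_1+\Omega(-x_2,x_1)$.

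For $\Omega=0$ this solution is an odd dipole traveling at speed $W$. For SQG it is the modon of Muraki and Snyder \cite{MS}; see Remark \ref{rem:id}. For $\Omega\ne0$ it has nonzero mass and its center moves on a circle of radius $W/|\Omega|$. In the Euler case
\begin{equation}\label{EulerPhi}
k=c_L^2,\qquad\Phi=2\Big(1-\frac{J_0(c_Lr)}{J_0(c_L)}\Big)\one_B,
\end{equation}
where $c_L$ is the first positive zero of $J_1$. One then recovers the Lamb--Chaplygin dipole for $\Omega=0$, and dipoles of the type found by Flierl, Stern and Whitehead \cite{FSW} for $\Omega\neq0$.

\subsection{Background on circular modons}

\subsubsection{Modons and their planar stability}
The SQG modon was computed in \cite{MS}. Johnson and Crowe \cite{JC} expanded it in Zernike polynomials and used it to model mesoscale dipoles in the ocean. In their simulations it persists for long times, whereas the next radial mode breaks up quickly.

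Cao, Qin, Zhan and Zou \cite{CQZZ} constructed the traveling modon of the generalized SQG equation variationally. They proved its orbital stability among sufficiently regular solutions that are odd in $x_2$ and nonnegative for $x_2>0$. Lai, Qin and Zhan \cite{LQZ} obtained a variational stability result for QGSW. Such arguments take place in a half-plane, and so give no information on perturbations that tilt the dipole or unbalance its halves.

More is known for the Euler equation. Abe and Choi \cite{AC} proved orbital stability of the Lamb--Chaplygin dipole under the same symmetry and sign conditions, and the sign condition was removed in \cite{ACJQ}. Without symmetry, Li, Song and Zhou \cite{LSZ} proved spectral stability using the index theory of \cite{LZ1}. Numero and Ventura \cite{NV} obtained spectral stability together with a sharp quadratic bound on the linearized flow. Both proofs diagonalize the energy--enstrophy form by Bessel functions. To our knowledge, spectral stability without symmetry was open for every other model listed above, and for the dipoles with $\Omega\ne0$ even in the Euler case.

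\subsubsection{Columnar dipoles in three dimensions}
A planar Euler flow is also an $x_3$-independent solution of the three-dimensional quasi-geostrophic equation
\begin{equation}\label{3d}
\pa_tq+\na^\perp\psi\cdot\na q=0,\qquad-(\Delta+\pa_3^2)\psi=q,
\end{equation}
in which $\na$ and $\Delta$ are horizontal. Dritschel and de la Torre Ju\'arez \cite{DT} observed numerically that tall vortex columns break down in this model. For a strongly stratified fluid without rotation, Billant and Chomaz \cite{BC} derived a long-wave zigzag instability of the Lamb--Chaplygin dipole by a multiple-scale expansion. We know of no earlier rigorous determination of the unstable wavenumbers of this dipole under \eqref{3d}.

\subsection{Main results}

\subsubsection{On linear stability of circular modons}
Put $U=\na^\perp\Psi$. In the moving frame, the linearization of \eqref{eq} at $\theta_*$ is $\pa_t\eta=\cL\eta$, where
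\begin{equation}\label{lin}
\cL\eta=-U\cdot\na\eta-\na^\perp G\eta\cdot\na\theta_* .
\end{equation}
We realize $\cL$ with its maximal domain on $X=L^1(\RR^2)\cap L^2(\RR^2)$. If $|\xi|\widehat G\in L^2_{\rm loc}$, one may also take $X=L^2(\RR^2)$. This is the case for SQG, for generalized SQG with $s<1$, and for QGSW. The infinitesimal rigid motions of the modon form the space
\[
\cT=\spn\{\pa_1\theta_*,\ \pa_2\theta_*,\ \pa_\varphi\theta_*\},\qquad\pa_\varphi=x_1\pa_2-x_2\pa_1 .
\]

\begin{theorem}[Linear stability of circular modons]\label{thm1}
Assume \eqref{G}, and let $W>0$ and $\Omega\in\RR$.

\noindent{\rm(i)} Spectral stability: $\cL$ generates a strongly continuous group on $X$, and
\[
\|e^{t\cL}\|_{X\to X}\le C(1+t^2),\qquad\sigma(\cL)\subset i\RR .
\]
If $\Omega=0$, there is a solution that grows like $t^2$.

\noindent{\rm(ii)} Stability modulo rigid motions: for every $\eta_0\in L^2$ supported in $\overline B$,
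\[
\sup_{t\in\RR}\ \dist_{L^2}(e^{t\cL}\eta_0,\cT)\le C\|\eta_0\|_{L^2}.
\]

\noindent{\rm(iii)} Perturbations outside the core: if $\Omega=0$, then for every $R>0$ and every $\eta_0\in L^\infty$ supported in $B_R$,
\[
\sup_{t\ge0}\ \dist_{L^2}(e^{t\cL}\eta_0,\cT)\le C_R\|\eta_0\|_{L^\infty}.
\]
\end{theorem}

\noindent\textit{Comments on Theorem \ref{thm1}.}

\smallskip
\noindent\textit{1. Scope.} No parity or sign is imposed on $\eta_0$. Part (ii) includes all isovortical perturbations $\na^\perp\chi\cdot\na\theta_*$ with $\chi$ smooth. For the Lamb--Chaplygin dipole, part (i) is essentially contained in \cite{LSZ,NV}. Parts (ii) and (iii) appear to be new even there, and they show that the growth found in \cite{NV} consists of rigid motions alone. The theorem is linear, and we make no claim about nonlinear stability. The range $s<\frac12$ is not covered, because the last term of \eqref{lin} then loses derivatives.

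\smallskip
\noindent\textit{2. New ingredients in the proof.} For SQG there is no closed formula for the eigenvalues of $\one_BG\one_B$. We replace it by an exact relation between angular sectors. On sector $m$, with one moment removed, the energy is unitarily equivalent to the energy on the whole of sector $m+2$ (Lemma \ref{lem:shift}). For the Laplacian this reflects the familiar fact that the buckling eigenvalues of a disk are also Dirichlet eigenvalues. The relation reduces everything to a comparison of top eigenvalues, for which positivity of the kernel is enough.

We also need no index formula. The derivatives of $\Phi$ of order at most two span an invariant space, and the conserved quadratic form controls the distance to it. Three Casimirs then reduce this space to $\cT$. The use of higher Casimirs to remove a degeneracy goes back at least to \cite{WS}.

\subsubsection{Instability of the columnar dipole with a sharp threshold}
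Let $\omega=-W\pa_2\Phi$, with $\Phi$ as in \eqref{EulerPhi}, be the Lamb--Chaplygin dipole, and let $U$ be its velocity in the moving frame. Under the linearization of \eqref{3d}, a perturbation $\eta(t,x)e^{i\kappa x_3}$ obeys $\pa_t\eta=\cL_\kappa\eta$, where
\[
\cL_\kappa\eta=-U\cdot\na\eta-\na^\perp(\kappa^2-\Delta)^{-1}\eta\cdot\na\omega\qquad\text{on }L^2(\RR^2).
\]

\begin{theorem}[Unstable spectrum of the columnar dipole]\label{thm2}
The equation
\begin{equation}\label{cutoff}
\frac{\nu J_0(\nu)}{J_1(\nu)}+\frac{\kappa K_0(\kappa)}{K_1(\kappa)}=0,\qquad\nu=\sqrt{c_L^2-\kappa^2},
\end{equation}
has exactly one root $\kappa_c$ in $(0,c_L)$.

\noindent{\rm(i)} If $\kappa\ge\kappa_c$, then $\sigma(\cL_\kappa)\subset i\RR$.

\noindent{\rm(ii)} If $0<\kappa<\kappa_c$, then $\sigma(\cL_\kappa)\setminus i\RR$ consists of two algebraically simple real eigenvalues $\pm\sigma_\kappa$, with $\sigma_\kappa>0$.

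\noindent{\rm(iii)} As $\kappa\to0^+$, one has $\sigma_\kappa/\kappa\to\sqrt{3/2}\,W$.
\end{theorem}

\noindent\textit{Comments on Theorem \ref{thm2}.}

\smallskip
\noindent\textit{1. The threshold.} Numerically $\kappa_c\approx2.44$. The same operator governs baroclinic perturbations of the barotropic dipole in the two-layer model, with $\kappa^{-1}$ the deformation radius. That dipole therefore has a growing mode exactly when its radius is less than $\kappa_c$ deformation radii.

\smallskip
\noindent\textit{2. Method.} Parity in $x_1$ makes the problem a separable Hamiltonian system in the sense of Lin and Zeng \cite{LZ2}. We count its unstable modes directly. This gives a variational formula for $\sigma_\kappa$, from which (iii) follows.

\subsection{Structure of the paper}\mbox{}

\noindent\textit{1. Outline for Theorem \ref{thm1}.} Sections \ref{s21} and \ref{s22} construct $\Phi$ and prove a coercivity estimate. Section \ref{s23} reduces the dynamics to a Hamiltonian system on the disk. Section \ref{s24} proves (ii), and Section \ref{s25} adds the exterior perturbation to obtain (i) and (iii).

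\noindent\textit{2. Outline for Theorem \ref{thm2}.} Section \ref{s31} finds the signature of the quadratic form in each parity class. Section \ref{s32} deduces the spectrum and the long-wave limit.

\subsection{Notations}
We write $x=(r\cos\varphi,r\sin\varphi)$, $z=x_1+ix_2$ and $B_R=\{r<R\}$. The symbols $(\cdot,\cdot)$, $\|\cdot\|$ and $\dist$ refer to $L^2$. Functions in $L^2(B)$ are extended by zero, and spaces are complexified when needed. The Bessel functions are denoted by $J_m,I_m,K_m$, and $\hat\eta(\xi)=\int e^{-ix\cdot\xi}\eta\,dx$. Constants $c,C>0$ may depend on $G$, $W$ and $\Omega$.

\section{On the linear stability of circular modons}

We prove Theorem \ref{thm1} in this section, assuming \eqref{G} throughout.

\subsection{The energy in angular sectors}\label{s21}
Only $\na G$ enters \eqref{eq}, so the kernel of $G$ matters only up to an additive constant. We take
\[
G(x)=\int\big(e^{-|x|^2/4t}-\one_{\{t>1\}}\big)\frac{d\mu(t)}{4\pi t}.
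\]
Splitting the integrals dyadically in $t$ gives
\begin{equation}\label{bounds}
\widehat G(\xi)\le C(|\xi|^{-1}+|\xi|^{-2}),\qquad|\na^jG(x)|\le C(|x|^{-j-1}+|x|^{-j}),\quad j=1,2,
\end{equation}
and $|G(x)|\le C_R|x|^{-1}$ on $B_R$. By the usual potential estimates, $G\eta$ is locally bounded if $\eta\in L^4(B)$ and locally log-Lipschitz if $\eta\in L^\infty(B)$.

For $\eta\in X$, the function $\xi\widehat G\hat\eta$ lies in $L^1(\{|\xi|<1\})$ and in $L^2(\{|\xi|>1\})$. Therefore
\begin{equation}\label{map}
\|\na G\eta\|_{L^2(B_R)}\le C_R\|\eta\|_X .
\end{equation}
In particular the self-adjoint operator $G_B=\one_BG\one_B$ maps $L^2(B)$ into $H^1(B)$, so it is compact on $L^2(B)$. By Fubini's theorem,
\begin{equation}\label{energy}
(G_B\eta,\eta)=\frac1{4\pi^2}\int\widehat G|\hat\eta|^2d\xi\qquad\text{if }\eta\in L^2(B),\ \int\eta=0 .
\end{equation}

Let $V_m\subset L^2(B)$ be the space of functions $f(r)e^{im\varphi}$. Each $V_m$ is invariant under $G_B$, and complex conjugation exchanges $V_m$ and $V_{-m}$. For $m\ge1$ we have $G(fe^{im\varphi})=e^{im\varphi}\int_0^1G_m(r,\rho)f(\rho)\rho\,d\rho$, where
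\begin{equation}\label{Gm}
G_m(r,\rho)=\int e^{-(r^2+\rho^2)/4t}\,I_m\Big(\frac{r\rho}{2t}\Big)\frac{d\mu(t)}{2t},\qquad r,\rho>0 .
\end{equation}
Since $I_m>I_{m+1}>0$ on $(0,\infty)$ \cite{Soni}, these kernels are positive and strictly decreasing in $m$. We apply the standard Perron--Frobenius argument in each sector (compare \cite[Appendix C]{FLS}). The largest eigenvalue $\lambda_m$ of $G_B$ on $V_m$ is simple and has a positive radial profile. Testing sector $m$ with the profile of sector $m+1$ gives
\begin{equation}\label{order}
\lambda_1>\lambda_2>\lambda_3>\dots>0 .
\end{equation}

For $m\ge0$, set $V_m^0=\{\eta\in V_m:\eta\perp z^m\}$ and $S_m=H_0^1(B)\cap V_{m+1}$.

\begin{lemma}[Shift of the angular sector]\label{lem:shift}
For every $m\ge0$, the maps $\pa_z:S_m\to V_m^0$ and $\pa_{\bar z}:S_m\to V_{m+2}$ are bijections. Moreover, for $\chi\in S_m$,
\[
\|\pa_z\chi\|=\|\pa_{\bar z}\chi\|,\qquad(G_B\pa_z\chi,\pa_z\chi)=(G_B\pa_{\bar z}\chi,\pa_{\bar z}\chi).
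\]
\end{lemma}

\begin{proof}
The operator $\pa_z$ lowers the angular index by one, and $\pa_{\bar z}$ raises it by one. Since $\chi\in H_0^1(B)$, both derivatives have zero mean and both Fourier transforms have modulus $\frac12|\xi||\hat\chi|$. The two identities follow from Plancherel's theorem and \eqref{energy}. By Poincar\'e's inequality, both maps are injective with closed range.

A function $\eta\in V_m$ is orthogonal to $\pa_zS_m$ exactly when it is orthogonal to $\pa_zH_0^1(B)$, that is, when it is holomorphic in $B$. This means $\eta\in\CC z^m$. Likewise, a function in $V_{m+2}$ orthogonal to $\pa_{\bar z}S_m$ is antiholomorphic. It must vanish, because its angular index is positive.
\end{proof}

\subsection{The profile and coercivity of the quadratic form}\label{s22}
Define
\[
k=\lambda_2^{-1},\qquad L=1-kG_B,\qquad Q(\eta)=(L\eta,\eta).
\]

\begin{proposition}[Profile and coercivity]\label{prop:profile}
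There is a radial function $\Phi\in C^{1,1}(\RR^2)$, vanishing outside $B$ and satisfying \eqref{Phi}, such that $\Phi'<0$ and $b:=r(\Phi'/r)'>0$ on $(0,1)$. Put $\cN=\spn\{\pa_1^2\Phi,\pa_1\pa_2\Phi,\pa_2^2\Phi\}$. Then there is $\delta>0$ such that
\begin{equation}\label{coercive}
Q(\eta)\ge\delta\dist(\eta,\cN)^2\qquad\text{for all }\eta\in L^2(B)\text{ with }\eta\perp1,x_1,x_2 .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. Construction of $\Phi$.} Let $b(r)e^{2i\varphi}$, with $b>0$, be a top eigenfunction in $V_2$. It belongs to $H^1(B)\subset L^4(B)$. The eigenvalue equation then shows that it is bounded, and hence log-Lipschitz on $\overline B$. Being continuous and in $V_2$, it vanishes at the origin, so $b(r)\le C\sqrt r$. Define
\[
\Phi'(r)=-r\int_r^1\frac{b(\rho)}\rho\,d\rho\quad(r<1),\qquad\Phi(r)=0\quad(r\ge1),
\]
with $\Phi$ continuous. The functions $\Phi'/r$ and $\Phi''=b+\Phi'/r$ are bounded, and $\Phi'(1)=0$. Thus $\Phi\in C^{1,1}(\RR^2)$, and in $B$
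\begin{equation}\label{hess}
4\pa_{\bar z}^2\Phi=(\pa_1^2-\pa_2^2)\Phi+2i\pa_1\pa_2\Phi=b(r)e^{2i\varphi}.
\end{equation}
The radial function $L\Phi$ therefore satisfies $\pa_{\bar z}^2L\Phi=0$ in $B$. This forces $L\Phi=\frac a2r^2+\text{const}$ for some $a\in\RR$.

Differentiating gives $L\pa_2\Phi=ax_2$. Pair this with $f_1(r)\sin\varphi$, where $f_1>0$ is the top profile in $V_1$:
\[
(1-k\lambda_1)(\Phi'\sin\varphi,f_1\sin\varphi)=a\,(x_2,f_1\sin\varphi).
\]
Both factors on the left are negative, so $a>0$. We multiply $b$ by $k/a$ and obtain \eqref{Phi}.

\smallskip
\noindent\textbf{Step 2. Coercivity.} The constrained space in \eqref{coercive} is the sum of $V_0^0$, $V_1^0$, $\overline{V_1^0}$ and the $V_m$ with $|m|\ge2$, where the bar denotes conjugation. This sum is orthogonal both in $L^2$ and for $Q$.

By \eqref{order}, $Q\ge(1-\lambda_3/\lambda_2)\|\cdot\|^2$ on $V_m$ for $|m|\ge3$. Lemma \ref{lem:shift} with $m=1$ gives the same bound on $V_1^0$ and its conjugate. On $V_2$ the form is nonnegative with null space $\CC\pa_{\bar z}^2\Phi$, and similarly on $V_{-2}$. Since $\pa_{\bar z}\Phi\in S_0$, Lemma \ref{lem:shift} with $m=0$ shows that $Q\ge0$ on $V_0^0$, with null space $\CC\Delta\Phi$.

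So $Q$ is nonnegative on the constrained space, and its null space there is $\cN$. As $G_B$ is compact, the rest of the spectrum of this form is bounded away from zero.
\end{proof}

\begin{remark}[Identification of the modon]\label{rem:id}
In \cite{MS,JC} a modon is a continuous function $\theta=f(r)\sin\varphi$ that vanishes outside $B$ and solves $\theta=k'(G\theta-Wx_2)$ in $B$. The fundamental one has the least $k'>0$. Any such $\theta$ lies in $H_0^1(B)$, and $\pa_1\theta\in V_2+V_{-2}$ is an eigenfunction of $G_B$ with eigenvalue $1/k'$. Hence $k'\ge k$, with equality only for $\theta=-W\pa_2\Phi$.
\end{remark}

\subsection{Reduction to a Hamiltonian system on the disk}\label{s23}
For the Lamb--Chaplygin dipole, the reduction to the disk and the factorization \eqref{ham} appear in \cite{LSZ}, and the splitting of the evolution used in \eqref{duhamel} appears in \cite{NV}. We check that they survive when $U$ is less regular.

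The field $U$ is the sum of a rigid field and the bounded field $G\na^\perp\theta_*$. It is divergence-free and locally log-Lipschitz. It is tangent to $\pa B$, since $\Psi$ is constant there. Hence it has a unique global flow, which preserves Lebesgue measure and the disk $B$.

Transport by this flow is a strongly continuous group $e^{-tD}$ of isometries of $X$, and it commutes with $\one_B$. The operator $D$ is $U\cdot\na$ with its maximal domain. Indeed, $U\in H^1_{\rm loc}$ by \eqref{map}, and for divergence-free $H^1_{\rm loc}$ fields of at most linear growth, weak solutions of the transport equation in $L^\infty_{\rm loc}(\RR;L^2)$ are unique \cite{DL}. On $L^2(B)$ the operator $D$ is skew-adjoint. Its domain contains $C^1(\overline B)$, and therefore $H^1(B)$.

By \eqref{relation}, $\na^\perp\theta_*=k\one_BU$. Thus
\[
\cL=-D+\cK,\qquad\cK\eta=-\na^\perp G\eta\cdot\na\theta_*=k\one_BU\cdot\na G\eta .
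\]
By \eqref{map}, $\cK$ is bounded from $X$ to $L^2(B)$. Also $\int\cK\eta=0$, because $U$ is divergence-free and tangent to $\pa B$. It follows that $\cL$ generates a group on $X$ that leaves $L^2(B)$ invariant, and
\begin{equation}\label{ham}
\cL=-DL\quad\text{on }L^2(B).
\end{equation}
Write $\eta^{\rm out}(t)=e^{-tD}(\one_{B^c}\eta_0)$. Duhamel's formula gives
\begin{equation}\label{duhamel}
e^{t\cL}\eta_0=\eta^{\rm out}(t)+e^{t\cL}(\one_B\eta_0)+\int_0^te^{(t-s)\cL}\cK\eta^{\rm out}(s)\,ds .
\end{equation}
Finally, since $D$ is skew-adjoint, solutions in $L^2(B)$ satisfy
\begin{equation}\label{conserved}
Q(\eta(t))=Q(\eta_0),\qquad\frac d{dt}(\eta,p)=(\eta,LDp)\quad\text{for }p\in H^1(B).
\end{equation}

\subsection{Stability modulo rigid motions on the disk}\label{s24}
Consider the following subspaces of $L^2(B)$:
\[
\cP=\spn\{1,x_1,x_2,|x|^2\},\qquad\cZ=\spn\{\pa^\alpha\Phi:|\alpha|\le2\}.
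\]

\begin{lemma}[Finite-dimensional invariant spaces]\label{lem:alg}
We have $L\cZ\subset\cP$ and $D\cP=\cT\subset\cZ\subset H^1(B)$. In particular $\cL\cZ\subset\cT$. Moreover,
\begin{equation}\label{chain}
\cL\Phi=-\pa_\varphi\theta_*,\quad\cL\pa_\varphi\theta_*=W\pa_2\theta_*,\quad\cL\pa_2\theta_*=\Omega\pa_1\theta_*,\quad\cL\pa_1\theta_*=-\Omega\pa_2\theta_* .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{Phi} up to twice gives $L\cZ\subset\cP$. Each $\zeta\in\cZ$ equals $L\zeta+kG_B\zeta$, so it belongs to $H^1(B)$. From $kU=\na^\perp\theta_*$ in $B$ we get
\begin{equation}\label{DP}
D1=0,\quad kDx_1=\pa_2\theta_*,\quad kDx_2=-\pa_1\theta_*,\quad kD\tfrac{|x|^2}2=\pa_\varphi\theta_*=-W\pa_1\Phi .
\end{equation}
Hence $D\cP=\cT\subset\cZ$. The identities \eqref{chain} follow from \eqref{DP}, \eqref{Phi} and
\begin{equation}\label{LT}
L\pa_1\theta_*=k\Omega x_1,\qquad L\pa_2\theta_*=k\Omega x_2-kW,\qquad L\pa_\varphi\theta_*=-kWx_1 .\qedhere
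\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}\,{\rm(ii)}]
Write $\eta(t)=e^{t\cL}\eta_0$.

\smallskip
\noindent\textbf{Step 1. Distance to $\cZ$.} Let $M=\int\Phi>0$. The pairings of $\Phi,\pa_1\Phi,\pa_2\Phi,\Delta\Phi$ with $1,x_1,x_2,|x|^2$ form a triangular matrix with diagonal $M,-M,-M,4M$. We can therefore write
\[
\eta_0=\zeta_0+y_0,\qquad\zeta_0\in\cZ,\quad y_0\perp\cP,\quad\|y_0\|\le C\|\eta_0\| .
\]
By Lemma \ref{lem:alg}, $e^{t\cL}\zeta_0$ stays in $\cZ$, and $LD\cP\subset\cP$. By \eqref{conserved}, the pairings of $y(t)=e^{t\cL}y_0$ with $\cP$ then solve a homogeneous linear system of ODEs with zero data. So $y(t)\perp\cP$ for all $t$. Now \eqref{coercive} gives
\begin{equation}\label{distZ}
\delta\dist(\eta(t),\cZ)^2\le\delta\dist(y(t),\cN)^2\le Q(y(t))=Q(y_0)\le C\|\eta_0\|^2 .
\end{equation}

\smallskip
\noindent\textbf{Step 2. From $\cZ$ to $\cT$.} For $j=0,1,2$, put $\ell_j(\eta)=\int_B\theta_*^j\eta$. Since $D\theta_*^j=0$, these functionals are conserved and vanish on $\cT=D\cP$.

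The space $\cT$ is spanned by $\pa_1\Phi$, $\pa_1\pa_2\Phi$ and $\Omega\pa_2\Phi-W\pa_2^2\Phi$. Hence $\cZ/\cT$ is spanned by $\Phi$, $\pa_2\Phi$ and $E:=(\pa_1^2-\pa_2^2)\Phi=b\cos2\varphi$. By angular orthogonality, $\ell_0(\pa_2\Phi)=\ell_0(E)=\ell_1(E)=0$. The diagonal entries are
\begin{equation}\label{casimir}
\ell_0(\Phi)=M,\quad\ell_1(\pa_2\Phi)=-W\|\pa_2\Phi\|^2,\quad\ell_2(E)=-\frac{\pi W^2}2\int_0^1(\Phi')^2\,b\,r\,dr ,
\end{equation}
and none of them is zero. Thus $\sum_j|\ell_j|$ is a norm on $\cZ/\cT$.

Let $\zeta(t)$ be the orthogonal projection of $\eta(t)$ onto $\cZ$. By conservation of $\ell_j$ and \eqref{distZ}, $|\ell_j(\zeta(t))|\le C\|\eta_0\|$. So $\dist(\zeta(t),\cT)\le C\|\eta_0\|$, and a second use of \eqref{distZ} finishes the proof.
\end{proof}

\begin{lemma}[Growth on the disk]\label{lem:growth}
For $\eta_0\in L^2(B)$ and $t\in\RR$,
\[
\|e^{t\cL}\eta_0\|\le C(1+|t|)\|\eta_0\|+Ct^2\Big|\int\eta_0\Big| .
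\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $\cT$, and put $\tau=\Pi\eta$. Since $\cT\subset\Dom D$, the operator $\Pi\cL$ extends boundedly to $L^2(B)$. Theorem \ref{thm1}\,(ii) and $\cL\cT\subset\cT$ give
\begin{equation}\label{ode}
\|\eta-\tau\|+\|\tau'-\cL\tau\|\le C\|\eta_0\| .
\end{equation}
If $\Omega\ne0$, then by \eqref{chain} the eigenvalues of $\cL|_\cT$ are $0$ and $\pm i\Omega$. They are distinct, so $e^{t\cL}|_\cT$ is bounded and the claim follows from \eqref{ode}.

If $\Omega=0$, write $\tau=a_1\pa_1\theta_*+a_2\pa_2\theta_*+a_3\pa_\varphi\theta_*$. Then $\cL\tau=Wa_3\pa_2\theta_*$. Since $\int\theta_*=0$, we also have $(\tau,x_1)=WMa_3$. By \eqref{conserved}, \eqref{DP} and \eqref{LT}, $\frac d{dt}(\eta,x_1)=-W\int\eta_0$. Hence $|a_3|\le C\|\eta_0\|+C|t||\int\eta_0|$. We insert this in \eqref{ode} and integrate.
\end{proof}

\subsection{Perturbations in the whole plane}\label{s25}

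\begin{proof}[Proof of Theorem \ref{thm1}\,{\rm(i)}]
The forcing $\cK\eta^{\rm out}(s)$ in \eqref{duhamel} has zero mean, and its norm is at most $C\|\eta_0\|_X$. Lemma \ref{lem:growth} therefore gives $\|e^{t\cL}\eta_0\|_X\le C(1+t^2)\|\eta_0\|_X$. Taking Laplace transforms in both time directions shows that every $\lambda\notin i\RR$ is in the resolvent set. For $\Omega=0$, \eqref{chain} gives
\[
e^{t\cL}\Phi=\Phi-t\,\pa_\varphi\theta_*-\tfrac12Wt^2\,\pa_2\theta_* .\qedhere
\]
\end{proof}

For part (iii) we need to know how quickly the exterior fluid is swept past the modon.

\begin{lemma}[Escape of exterior particles]\label{lem:escape}
Let $\Omega=0$ and $R>1$. There are $c,C>0$ such that, for all $t\ge0$, the points of $B_R\setminus B$ whose trajectory lies in $B_{ct}$ at time $t$ form a set of measure at most $Ce^{-ct}$.
\end{lemma}

\begin{proof}
Since $\theta_*=-W\Phi'\sin\varphi$, we have $\Psi=-x_2g(r)$ with $g(1)=0$. By \eqref{hess}, $\pa_1\Psi=-\frac W2G(b\sin2\varphi\,\one_B)$. Formula \eqref{Gm} gives
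\[
rg'(r)=W\int_0^1G_2(r,\rho)b(\rho)\rho\,d\rho>0,
\]
and $g'$ is continuous because $\Psi\in C^1$. An exterior trajectory satisfies
\[
\dot x_1=-g-\frac{x_2^2g'}r\le0,\qquad\dot x_2=\frac{x_1x_2g'}r,
\]
and it conserves $h=|x_2|g(r)$. We may assume $h>0$.

Let $N_\pm=\{r\ge1,\ |x_1\mp1|\le\frac12,\ |x_2|\le\frac12\}$. Outside $N_+\cup N_-$ we have $\dot x_1\le-c_0$ for some $c_0>0$. Since $x_1$ is monotone, the times at which $|x_1\mp1|\le\frac12$ form an interval, and $\log|x_2|$ is monotone on that interval. While the particle is in $N_\pm$, the derivative of $\log|x_2|$ is bounded away from zero, and $h/g(2)\le|x_2|\le\frac12$. So the total time spent in $N_\pm$ is at most $C\log(2+1/h)$. Consequently
\[
x_1(t)\le R-c_0t+C\log(2+1/h).
\]
Thus $|x(t)|<c_0t/2$ forces $h\le Ce^{-c_1t}$ for some $c_1>0$. Finally, $g(r)\ge c_2(r-1)$ on $[1,R]$, so the set $\{h\le\varepsilon\}\cap(B_R\setminus B)$ has measure at most $C\sqrt\varepsilon$.
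\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}\,{\rm(iii)}]
Normalize $\|\eta_0\|_{L^\infty}=1$. Since $\cT$ is invariant, part (ii) gives $\dist(e^{t\cL}f,\cT)\le C\dist(f,\cT)$ for $f\in L^2(B)$. By \eqref{duhamel}, it suffices to show that
\begin{equation}\label{integrable}
\int_0^\infty\dist(\cK\eta^{\rm out}(s),\cT)\,ds\le C_R .
\end{equation}
The integrand is bounded, so we may assume $cs\ge2$, with $c$ from Lemma \ref{lem:escape}.

Split $\eta^{\rm out}(s)$ at radius $cs$. By that lemma, the inner part has $X$-norm at most $C_Re^{-cs/2}$. Let $v$ be the velocity induced by the outer part. By \eqref{bounds}, $|v(x)-v(0)|\le C_Rs^{-2}$ on $B$. Moreover $v(0)\cdot\na\theta_*\in\cT$. So the integrand in \eqref{integrable} is at most $C_R(e^{-cs/2}+s^{-2})$.
\end{proof}

\section{Sharp instability threshold for the columnar dipole}

This section proves Theorem \ref{thm2}. Now $k$ and $\Phi$ are given by \eqref{EulerPhi}, and $\theta_*=\omega$. For $\kappa\ge0$ put
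\[
L_\kappa=1-k\one_B(\kappa^2-\Delta)^{-1}\one_B,\qquad Q_\kappa(\eta)=(L_\kappa\eta,\eta).
\]
As in Section \ref{s23}, the exterior part of a solution is transported isometrically. On $L^2(B)$ we have $\cL_\kappa=-DL_\kappa$, and $Q_\kappa$ is conserved. For $\eta\in L^2(B)$ of zero mean, \eqref{energy} gives
\begin{equation}\label{diff}
Q_\kappa(\eta)=Q_0(\eta)+\frac{k\kappa^2}{4\pi^2}\int\frac{|\hat\eta|^2}{|\xi|^2(|\xi|^2+\kappa^2)}\,d\xi .
\end{equation}
On such functions $Q_\kappa$ is strictly increasing in $\kappa$. It is also norm continuous for $\kappa\ge0$, because $|\hat\eta(\xi)|\le C|\xi|\|\eta\|$.

\subsection{The quadratic form in each parity class}\label{s31}
Let $H_+$ and $H_-$ consist of the functions in $L^2(B)$ that are even and odd in $x_1$, respectively. The operator $L_\kappa$ preserves these spaces, and $D$ exchanges them. Since $1,\omega\in\ker D$, the range of $D$ lies in $H_+^0\oplus H_-$, where
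\[
H_+^0=\{\eta\in H_+:\eta\perp1,\omega\}.
\]
The function $J_1(c_Lr)$ has a single critical point in $(0,1)$. So each nonzero, nonextremal level set of $\omega$ is one closed orbit, symmetric in $x_1$. A flow-invariant function is constant on almost every such orbit, and therefore
\begin{equation}\label{ker}
\ker D\cap H_-=\{0\}.
\end{equation}

\begin{lemma}[The even class]\label{lem:even}
Let $\omega^\sharp=x\cdot\na\omega+\omega$. On $H_+^0$ the form $Q_0$ is nonnegative, and its null space is contained in $\spn\{\pa_1^2\Phi,\pa_2^2\Phi,\omega^\sharp\}$. For $\kappa>0$, the form $Q_\kappa$ is coercive on $H_+^0$.
\end{lemma}

\begin{proof}
Let $\psi=(-\Delta)^{-1}\omega$. Then $(-\Delta)^{-1}\omega^\sharp=x\cdot\na\psi-\psi$, and $k\psi=\omega+kWx_2$ in $B$. Hence $L_0\omega^\sharp=2\omega$. Integration by parts gives $(\omega^\sharp,\omega)=0$ and $(\omega^\sharp,x_2)=-2(\omega,x_2)\ne0$.

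Given $\eta\in H_+^0$, choose $a$ so that $\eta-a\omega^\sharp\perp x_2$. This function is also orthogonal to $1$ and $x_1$, and $Q_0(\eta)=Q_0(\eta-a\omega^\sharp)$. The assertions on $Q_0$ now follow from \eqref{coercive}. For $\kappa>0$, \eqref{diff} shows that $Q_\kappa$ is positive definite on $H_+^0$. It is coercive because $1-L_\kappa$ is compact.
\end{proof}

\begin{lemma}[The odd class]\label{lem:odd}
Equation \eqref{cutoff} has a unique root $\kappa_c\in(0,c_L)$. If $\kappa\ge\kappa_c$, then $L_\kappa\ge0$ on $H_-$. If $0<\kappa<\kappa_c$, then $L_\kappa|_{H_-}$ is invertible and has exactly one negative eigenvalue, counted with multiplicity.
\end{lemma}

\begin{proof}
Functions in $H_-$ are orthogonal to $1$ and $x_2$. By \eqref{coercive} and \eqref{diff}, for $\kappa>0$ the form $Q_\kappa$ is positive definite on the hyperplane $H_-\cap x_1^\perp$. So $L_\kappa|_{H_-}$ has at most one nonpositive eigenvalue. The space $H_-$ contains all functions $f(r)\cos\varphi$ and has no radial component. By \eqref{order} for the kernel $(\kappa^2-\Delta)^{-1}$, the lowest eigenvalue is $1-k\lambda_1(\kappa)$.

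The function $\lambda_1(\kappa)$ is continuous and strictly decreasing. It satisfies $\lambda_1(0)>1/k$ and $\lambda_1(\kappa)<\kappa^{-2}$. Hence it equals $1/k$ at exactly one point $\kappa_c$, and $\kappa_c\in(0,c_L)$.

For $\kappa\in(0,c_L)$, the potential of a null vector of $L_\kappa$ in $V_1$ has radial profile proportional to $J_1(\nu r)$ in $B$ and to $K_1(\kappa r)$ outside. The $C^1$ matching condition at $r=1$ is \eqref{cutoff}. Conversely, any root of \eqref{cutoff} gives such a null vector. Its profile is positive because $\nu<c_L$, so it is the top eigenfunction and $\kappa=\kappa_c$.
\end{proof}

\subsection{The growing mode}\label{s32}

\begin{proof}[Proof of Theorem \ref{thm2}]
\textbf{Step 1. Upper bound on the number of growing modes.} For $\kappa>0$, the operator $\cL_\kappa$ is a compact perturbation of the skew-adjoint operator $-D$. Its spectrum off $i\RR$ therefore consists of eigenvalues. A corresponding generalized eigenfunction decays in one time direction. Its exterior part has constant norm, so it is supported in $\overline B$. Reflection in $x_1$ anticommutes with $\cL_\kappa$, so it is enough to consider eigenvalues with positive real part.

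Let $\mathcal U$ be the span of their generalized eigenfunctions. It lies in the range of $D$, and hence in $H_+^0\oplus H_-$. The form $Q_\kappa$ vanishes on $\mathcal U$, since it is conserved and these solutions decay as $t\to-\infty$.

If $\kappa\ge\kappa_c$, Lemmas \ref{lem:even} and \ref{lem:odd} force $\mathcal U\subset\ker L_\kappa\subset\ker\cL_\kappa$. Thus $\mathcal U=\{0\}$, which proves (i). If $\kappa<\kappa_c$, then $Q_\kappa$ is positive definite on a hyperplane of $H_+^0\oplus H_-$, so $\dim\mathcal U\le1$.

\smallskip
\noindent\textbf{Step 2. Existence of the growing mode.} Let $0<\kappa<\kappa_c$, and work with real functions. Define $\sigma_\kappa\ge0$ by
\begin{equation}\label{min}
\sigma_\kappa^2=\inf\big\{Q_\kappa(Dw):\ w\in H_-\cap\Dom D,\ (L_\kappa^{-1}w,w)=-1\big\}.
\end{equation}
The admissible set is nonempty, by Lemma \ref{lem:odd} and the density of $\Dom D$. Let $w_n$ be a minimizing sequence. By Lemma \ref{lem:even}, $Dw_n$ is bounded.

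Suppose that $\|w_n\|\to\infty$ along a subsequence, and put $v_n=w_n/\|w_n\|$. Then $Dv_n\to0$, so $v_n\rightharpoonup0$ by \eqref{ker}. As $L_\kappa^{-1}-1$ is compact on $H_-$, we get $(L_\kappa^{-1}v_n,v_n)\to1$. This contradicts the constraint, so $w_n$ is bounded.

A weak limit $w$ lies in $\Dom D$ and satisfies $(L_\kappa^{-1}w,w)\le-1$ and $Q_\kappa(Dw)\le\sigma_\kappa^2$. After rescaling it is a minimizer, and $\sigma_\kappa>0$ by \eqref{ker}. The Euler--Lagrange equation reads
\[
(L_\kappa Dw,Dv)+\sigma_\kappa^2(L_\kappa^{-1}w,v)=0\qquad\text{for }v\in H_-\cap\Dom D .
\]
By parity it also holds for $v\in H_+\cap\Dom D$. Hence $L_\kappa Dw\in\Dom D$ and $DL_\kappa Dw=\sigma_\kappa^2L_\kappa^{-1}w$. It follows that
\[
\eta=\sigma_\kappa L_\kappa^{-1}w-Dw\ne0\qquad\text{satisfies}\qquad\cL_\kappa\eta=\sigma_\kappa\eta .
\]
Together with Step 1, this proves (ii).

\smallskip
\noindent\textbf{Step 3. Upper bound for long waves.} From \eqref{EulerPhi} we have $\int\Phi=2\pi$ and $\|\omega\|^2=2\pi kW^2$. Therefore
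\[
\|\na\psi\|_{L^2(\RR^2)}^2=k^{-1}\|\omega\|^2+W(\omega,x_2)=4\pi W^2 .
\]
Since $\hat\psi$ is $\xi_2$ times a radial function, $\|\pa_2\psi\|^2=\frac34\|\na\psi\|^2=3\pi W^2$.

Recall that $Dx_1=\pa_2\omega/k$ and $L_0\pa_1\Phi=kx_1$. The operator $L_0$ is invertible on $V_{\pm1}$, since it has a negative eigenvalue there and is positive definite on a hyperplane. Using also \eqref{LT}, we obtain
\begin{equation}\label{test}
Q_0(Dx_1)=0,\quad\frac k{4\pi^2}\int\frac{|\widehat{Dx_1}|^2}{|\xi|^4}\,d\xi=\frac{3\pi W^2}k,\quad(L_0^{-1}x_1,x_1)=-\frac{2\pi}k .
\end{equation}
Testing \eqref{min} with a multiple of $x_1$ and using \eqref{diff} gives $\limsup_{\kappa\to0}\sigma_\kappa^2/\kappa^2\le\frac32W^2$.

\smallskip
\noindent\textbf{Step 4. Lower bound for long waves.} Let $w_\kappa$ be minimizers, along a sequence $\kappa\to0$ that realizes $\liminf\sigma_\kappa/\kappa$. For $\kappa\le1$, \eqref{diff} and Lemma \ref{lem:even} give $Q_\kappa\ge\kappa^2Q_1$ on $H_+^0$. By Step 3, $Dw_\kappa$ is therefore bounded.

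Let $P$ be the orthogonal projection onto $V_1+V_{-1}$, and set
\[
A_\kappa(w)=(L_\kappa^{-1}Pw,Pw)+\|w-Pw\|^2 .
\]
On the sectors $|m|\ge2$ we have $0<L_\kappa\le1$, so $A_\kappa(w_\kappa)\le-1$. The forms $A_\kappa$ converge in norm to $A_0$, which is a compact perturbation of the identity. The argument of Step 2 shows that $w_\kappa$ is bounded. Along a subsequence, $w_\kappa\rightharpoonup w$ and $Dw_\kappa\rightharpoonup Dw$, with $A_0(w)\le-1$ and $Q_0(Dw)=0$.

By Lemma \ref{lem:even}, $Dw$ is a combination of $\pa_2\omega$, $E=(\pa_1^2-\pa_2^2)\Phi$ and $\omega^\sharp$. It is orthogonal to $\omega^2,\omega^3\in\ker D$, and so is $\pa_2\omega$. Now $(\omega^\sharp,\omega^3)=\frac12\int\omega^4\ne0$ and $(E,\omega^3)=0$, which excludes $\omega^\sharp$. Then $(E,\omega^2)\ne0$, from \eqref{casimir}, excludes $E$.

By \eqref{ker} we conclude that $w=ax_1$, and $A_0(w)\le-1$ means $a^2\ge k/(2\pi)$. The Fourier transforms of $Dw_\kappa$ converge pointwise. Fatou's lemma in \eqref{diff}, together with \eqref{test}, gives
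\[
\liminf_{\kappa\to0}\frac{\sigma_\kappa^2}{\kappa^2}\ge a^2\,\frac{3\pi W^2}k\ge\frac32W^2 .
\]
This proves (iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} K. Abe and K. Choi, \emph{Stability of Lamb dipoles}, Arch. Ration. Mech. Anal. 244 (2022), 877--917.
\bibitem{ACJQ} K. Abe, K. Choi, I.-J. Jeong and G. Qin, \emph{Lamb dipole stability without sign condition}, arXiv:2609.33578.
\bibitem{BC} P. Billant and J.-M. Chomaz, \emph{Theoretical analysis of the zigzag instability of a vertical columnar vortex pair in a strongly stratified fluid}, J. Fluid Mech. 419 (2000), 29--63.
\bibitem{CQZZ} D. Cao, G. Qin, W. Zhan and C. Zou, \emph{Existence and stability of smooth traveling circular pairs for the generalized surface quasi-geostrophic equation}, arXiv:2103.04041.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.
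\bibitem{DT} D. G. Dritschel and M. de la Torre Ju\'arez, \emph{The instability and breakdown of tall columnar vortices in a quasi-geostrophic fluid}, J. Fluid Mech. 328 (1996), 129--160.
\bibitem{FSW} G. R. Flierl, M. E. Stern and J. A. Whitehead, \emph{The physical significance of modons: laboratory experiments and general integral constraints}, Dyn. Atmos. Oceans 7 (1983), 233--263.
\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016), 1671--1726.
\bibitem{JC} E. R. Johnson and M. N. Crowe, \emph{Oceanic dipoles in a surface quasi-geostrophic model}, J. Fluid Mech. (2023); arXiv:2211.05093.
\bibitem{LQZ} S. Lai, G. Qin and W. Zhan, \emph{Existence and stability of the Lamb dipoles for the quasi-geostrophic shallow-water equations}, arXiv:2206.02174.
\bibitem{LSZ} Z. Li, P. Song and T. Zhou, \emph{On the stability of Lamb-Chaplygin dipole for the 2D Euler equation}, arXiv:2605.01491.
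\bibitem{LZ1} Z. Lin and C. Zeng, \emph{Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. 275 (2022), no. 1347.
\bibitem{LZ2} Z. Lin and C. Zeng, \emph{Separable Hamiltonian PDEs and turning point principle for stability of gaseous stars}, Comm. Pure Appl. Math. 75 (2022), 2511--2572.
\bibitem{MS} D. J. Muraki and C. Snyder, \emph{Vortex dipoles for surface quasigeostrophic models}, J. Atmos. Sci. 64 (2007), 2961--2967.
\bibitem{NV} F. P. Numero and P. Ventura, \emph{Linear stability of the Lamb-Chaplygin dipole}, arXiv:2606.09775.
\bibitem{Soni} R. P. Soni, \emph{On an inequality for modified Bessel functions}, J. Math. and Phys. 44 (1965), 406--407.
\bibitem{WS} D. Wirosoetisno and T. G. Shepherd, \emph{Nonlinear stability of Euler flows in two-dimensional periodic domains}, Geophys. Astrophys. Fluid Dyn. 90 (1999), 229--246.
\end{thebibliography}
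\end{document}
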